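# Network Diversion in Quasi-Polynomial Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Network Diversion asks for a cheapest set of edges whose deletion forces all $s$–$t$ paths through a prescribed edge, while leaving at least one such path. Whether it is NP-hard on undirected graphs is a long-standing question. We give a deterministic exact algorithm for all undirected graphs that runs in time $n^{O(\log n)}$ for unit or polynomially bounded weights. Hence the problem is not NP-hard for such weights unless every problem in NP has a quasi-polynomial algorithm. The algorithm rests on a new min–max theorem. We also solve Two-Sets Cut-Uncut in quasi-polynomial time when one side has one terminal and the other has any fixed number.

## 1. Introduction

A *bond* of a connected graph is a cut whose two sides are connected. We study the following problem.

> **Two-Edge Bond.** Given a connected graph with positive integer edge weights and two distinct edges $e,f$, find a minimum-weight bond containing both.

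Network Diversion asks for a cheapest inclusion-minimal $s$–$t$ cut containing a given edge $f$. Adding the edge $e=st$ turns it into Two-Edge Bond.

In *Two-Sets Cut-Uncut* we must separate terminal sets $S$ and $T$ by a cheapest cut that keeps each set connected. The case $S=\{s_1,s_2\}$, $T=\{t\}$ is the *three-terminal connectivity-preserving cut* problem of Duan and Xu [8]. Adding $e=s_1t$ and $f=s_2t$ turns it into Two-Edge Bond as well.

### Previous results

- Curet [6] introduced Network Diversion in 2001. It is NP-hard on directed graphs. The undirected case is posed as open in [3, 4].
- It is polynomial on planar graphs. Cullenbine, Wood and Newman [5] handled $s$ and $t$ on a common face. Bentert, Drange, Fomin, Golovach and Korhonen [2] handled all unweighted planar graphs. Bentert, Drange, Fomin and Simonnes [3] obtained time $O(n\log n)$ with weights.
- On general graphs it is fixed-parameter tractable in the solution size $\ell$ [10], for example in time $2^{O(\ell^2\log \ell)}n^{O(1)}$ [9]. Bentert, Fomin, Hauser and Saurabh [4] give algorithms for several structural parameters. To my knowledge, no subexponential exact algorithm was known.
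- For the three-terminal problem, Duan [7] recently gave a polynomial-time $O(\log n)$-approximation.
- Two-Sets Cut-Uncut is W[1]-hard in the number of terminals, even if one side has a single terminal [2]. Whether it is NP-hard for some fixed number of terminals is left open in [4].

### New results

Let $n$ and $m$ be the numbers of vertices and edges. Running times omit factors polynomial in the input length.

**Theorem 1.** Two-Edge Bond can be solved deterministically in time $m^{O(\log \mathrm{OPT})}$, where $\mathrm{OPT}$ is the optimum weight.

Thus undirected Network Diversion and the three-terminal problem are solvable in time $n^{O(\log n)}$ for unit or polynomially bounded weights. Neither is NP-hard for such weights unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$, which would refute the Exponential Time Hypothesis. For arbitrary weights we obtain a $(1+\varepsilon)$-approximation in time $m^{O(\log(m/\varepsilon))}$.

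An *$e$–$f$ separator* is a vertex set that meets every path from an end of $e$ to an end of $f$. A cut *splits* a vertex set if that set meets both sides of the cut.

**Theorem 2.** Suppose some bond contains $e$ and $f$. The minimum weight of such a bond equals the maximum size of a multiset of $e$–$f$ separators of which no cut splits more members than its weight.

**Theorem 3.** Two-Sets Cut-Uncut with $|S|=k$ and $|T|=1$ can be solved in time $n^{O(k^2\log^3 n\log W)}$, where $W$ is the total edge weight. On unweighted simple graphs this is $n^{O(k^2\log^4 n)}$.

So the W[1]-hard case of [2] is not NP-hard for any fixed number of terminals, unless NP has quasi-polynomial algorithms.

I do not prove that Network Diversion is in P. Its exact complexity with exponentially large weights also remains open, as does Two-Sets Cut-Uncut with fixed $|S|,|T|\ge2$.

### Idea of the proof

As in Dijkstra's algorithm, we process edges $g$ in order of the weight of a cheapest bond through $e$ and $g$. The frontiers of this search are the separators of Theorem 2. They let us drop the connectivity constraints: it suffices to find a cheap cut that splits every frontier (Section 3).

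Frontiers can be large. We show that at certain frontiers the desired cut induces one of quasi-polynomially many partitions. Between two such frontiers, logarithmically many precomputed paths certify that every frontier is split (Section 4). Dynamic programming then finds the cut (Section 5).

## 2. Preliminaries

Graphs are connected and loopless, and may have parallel edges. The weights are $c:E\to\mathbb Z_{>0}$. We write $\delta(X)$ for the set of edges leaving $X$, and $d(X)=c(\delta(X))$. For disjoint $X,Y$, the weight of the edges between them is $c(X,Y)$. A vertex set is *connected* if it induces a connected subgraph.

We use three standard facts.

1. Every cut is a disjoint union of bonds. If the cut splits $Z$, so does one of these bonds, because a cut separates two vertices exactly when a path between them crosses it an odd number of times.
2. Two edges lie in a common bond if and only if they lie on a common cycle, where two parallel edges count as a cycle. Given a bond, join the ends of the two edges within each side. Given a cycle, delete the two edges and grow the two remaining paths into a partition of $V$ into connected sets. Both steps take polynomial time.
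3. Being equal or lying on a common cycle is an equivalence relation on edges.

### Levels and frontiers

Suppose each edge $g$ has a *level* $\lambda(g)\in\{0,\dots,\tau\}$, where $\tau\ge1$. For an integer $\theta$, let $\mathrm{Lo}_\theta$ be the set of ends of edges of level at most $\theta$. Let $\mathrm{Hi}_\theta$ be the set of ends of edges of level greater than $\theta$. The *frontier* at $\theta$ is
$$Z_\theta=\mathrm{Lo}_\theta\cap\mathrm{Hi}_\theta .$$
The sets $\mathrm{Lo}_\theta$ increase with $\theta$, and the sets $\mathrm{Hi}_\theta$ decrease. For each $\theta$ the two sets cover $V$, and no edge joins $\mathrm{Lo}_\theta\setminus Z_\theta$ to $\mathrm{Hi}_\theta\setminus Z_\theta$. This gives:

> **(F)** A connected set that meets $\mathrm{Lo}_p$ and $\mathrm{Hi}_q$ meets $Z_\theta$ for all $p\le\theta\le q$.

Define
$$\omega_\theta(g)=\frac{c(g)}{|\lambda(g)-\theta-\frac12|},\qquad \Lambda=\lceil\log_2 2\tau\rceil .$$
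For a fixed edge, as $\theta$ runs over $0,\dots,\tau-1$, each denominator $j-\frac12$ with $1\le j\le\tau$ occurs at most twice. Since $\sum_{j\le\tau}1/(j-\frac12)\le2\Lambda$, every $X\subseteq V$ satisfies
$$\sum_{\theta=0}^{\tau-1}\omega_\theta(\delta(X))\le4\Lambda\,d(X).\tag{1}$$

### Cheap cuts induce few partitions

The next lemma is a terminal version of the Karger–Stein bound on near-minimum cuts [11]. We prove it from two classical theorems.

- **Lovász–Cherkassky** [12]. In a capacitated undirected graph with terminal set $D$, there is a fractional packing of paths between distinct terminals of total value $\frac12\sum_{v\in D}\operatorname{mincut}(v,D-v)$.
- **Sauer–Shelah** [14]. A set family *shatters* $D$ if every subset of $D$ is the intersection of $D$ with a member. A family on $n$ points that shatters no set of size greater than $r$ has at most $(n+1)^r$ members.

**Lemma 1.** Let $\omega$ be positive rational edge weights such that every bond splitting $Z$ has $\omega$-weight at least 1. For an integer $\beta\ge1$, the family
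$$\{X\cap Z:\ X\subseteq V,\ \omega(\delta(X))\le\beta\}$$
has at most $(n+1)^{4\beta}$ members. It can be listed in polynomial time per member.

*Proof.* Suppose the family shatters $D\subseteq Z$, with $|D|\ge2$. Every cut splitting $D$ has $\omega$-weight at least 1. So, with capacities $\omega$, there is a path packing on $D$ of value at least $|D|/2$.

A uniformly random subset of $D$ separates the ends of each path with probability $1/2$. Hence some $A\subseteq D$ separates the ends of paths of total value at least $|D|/4$. Every $X$ with $X\cap D=A$ then has $\omega(\delta(X))\ge|D|/4$. Therefore $|D|\le4\beta$, and the size bound follows.

To list the family, decide the vertices of $Z$ one at a time and backtrack. One minimum-cut computation tests whether a partial decision extends to a member. ∎

## 3. The search and the min–max theorem

By Fact 2 we can test whether a bond through $e$ and $f$ exists. Assume it does, and note that $\mathrm{OPT}\ge2$.

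Put $u(e)=0$. For $g\ne e$, let $u(g)$ be the minimum weight of a bond containing $e$ and $g$, or $\infty$ if there is none. For $0\le\theta<\mathrm{OPT}$, let $G_\theta$ be the component containing $f$ of the graph $(V,\{g:u(g)>\theta\})$. These graphs shrink as $\theta$ grows.

The algorithm runs in rounds $\tau=1,\dots,\mathrm{OPT}$. Fix a round $\tau$ and define levels by
$$\lambda(g)=|\{\theta: 0\le\theta<\tau,\ g\in E(G_\theta)\}| .$$
For $0\le\theta<\tau$, the edges of $G_\theta$ are exactly those of level greater than $\theta$. So $\mathrm{Hi}_\theta=V(G_\theta)$. Also $\lambda(e)=0$, $\lambda(f)=\tau$, and $\lambda(g)\le u(g)$ for all $g$.

Call an edge $h\neq e$ *settled* if $u(h)=\lambda(h)<\tau$. We maintain the following invariant.

> At the start of round $\tau$ we know $G_0,\dots,G_{\tau-1}$. For every settled edge $h$ we have stored a bond of weight $u(h)$ through $e$ and $h$.

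Initially $G_0=G-e$ and no edge is settled. Round $\tau$ must find all edges $g$ with $\lambda(g)=u(g)=\tau$, with an optimal bond for each. If $f$ is among them, we stop. Otherwise we delete them from $G_{\tau-1}$ and take the component of $f$. This is $G_\tau$, and the invariant is restored.

**Lemma 2.** If a bond $K$ splits $Z_\theta$, where $0\le\theta<\tau$, then $u(g)\le\theta+c(K)$ for every $g\in K$. For $g\ne e$, a bond through $e$ and $g$ of at most this weight can be found in polynomial time.

*Proof.* If $e\in K$, use $K$ itself. Otherwise both ends of $e$ lie on one side of $K$. Choose $y\in Z_\theta$ on the other side, and an edge $h$ at $y$ of level $j\le\theta$.

The vertex $y$ lies in $G_j$ but $h$ does not, so $u(h)\le j$. Hence $h$ is settled. Let $D$ be its stored bond. Then $c(D)\le\theta$.

Contract all edges outside $K\cup D$. In the resulting graph, $K$ and $D$ are still bonds. So some cycle contains $e$ and $h$. This cycle visits both sides of $K$, so it contains an edge of $K$. That edge equals $g$ or lies on a common cycle with $g$.

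By Facts 2 and 3, the contracted graph has a bond through $e$ and $g$, and we can find one. It is a bond of $G$ contained in $K\cup D$. ∎

**Lemma 3.**

(a) A cut $C$ splits $Z_\theta$ for at most $c(C)$ values $\theta\in\{0,\dots,\tau-1\}$.

(b) Every bond splitting $Z_\theta$ has $\omega_\theta$-weight at least 1.

*Proof.* Let $K$ be a bond splitting $Z_\theta$, and let $M$ be the largest level in $K$. The connected graph $G_\theta$ contains $Z_\theta$, so it contains an edge of $K$. Thus $M>\theta$. Lemma 2 and $\lambda\le u$ give $M\le\theta+c(K)$. Hence
$$M-c(K)\le\theta<M.\tag{2}$$
This proves (a) for bonds, and Fact 1 extends it to all cuts.

Now let $g\in K$ have level $j<M$. Both sides of $K$ meet $\mathrm{Lo}_j$ and $\mathrm{Hi}_j$, so $K$ splits $Z_j$ by (F). Applying (2) to $j$ gives $j\ge M-c(K)$.

So all levels in $K$ lie in $[M-c(K),M]$. Together with (2), this gives $|\lambda(g)-\theta-\frac12|<c(K)$ for all $g\in K$. Summing $\omega_\theta$ over $K$ proves (b). ∎

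**Proof of Theorem 2.** Each side of a bond through $e$ and $f$ contains a path from an end of $e$ to an end of $f$. Such a bond therefore splits every $e$–$f$ separator, so the maximum is at most $\mathrm{OPT}$.

Conversely, take $\tau=\mathrm{OPT}$. The sets $Z_0,\dots,Z_{\tau-1}$ are $e$–$f$ separators by (F). They satisfy the cut condition by Lemma 3(a). ∎

Call a cut *tight* if it has weight at most $\tau$ and splits all of $Z_0,\dots,Z_{\tau-1}$. By Lemma 3(a), its weight is exactly $\tau$. A tight cut need not be a bond.

**Lemma 4.** Let $\lambda(g)=\tau$. Then $u(g)=\tau$ if and only if $g$ lies in a tight cut. From such a cut we can compute an optimal bond through $e$ and $g$ in polynomial time.

*Proof.* By (F), a bond through $e$ and $g$ splits all $\tau$ frontiers. So it is tight if its weight is $\tau$.

Conversely, decompose a tight cut containing $g$ into bonds. Their weights sum to $\tau$, and each frontier is split by one of them. By Lemma 3(a), each of these bonds $K$ must split $Z_\theta$ for exactly $c(K)$ values of $\theta$.

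In particular, the bond $K$ containing $g$ splits some $Z_\theta$ with $\theta\le\tau-c(K)$. Lemma 2 gives a bond through $e$ and $g$ of weight at most $\tau$. It is optimal, since $u(g)\ge\lambda(g)=\tau$. ∎

## 4. The structure of tight cuts

In round $\tau$ we compute two kinds of objects.

**Partitions of frontiers.** For $0\le\theta<\tau$, let
$$\mathcal A_\theta=\{X\cap Z_\theta:\ \omega_\theta(\delta(X))\le10\Lambda\}.$$
By Lemmas 1 and 3(b), this family has at most $(n+1)^{40\Lambda}$ members and can be listed. It is closed under complementation within $Z_\theta$.

**Paths.** For $0\le p<q<\tau$, form a network $N_{pq}$ as follows. Keep the edges with levels in $(p,q]$, with capacities $c$, and delete the vertices of $\mathrm{Lo}_p\cap\mathrm{Hi}_q$. The remaining vertices of $\mathrm{Lo}_p$ are sources, and those of $\mathrm{Hi}_q$ are sinks.

In each distinct network, compute a maximum flow and decompose it into at most $m$ source–sink paths, discarding cycles. Let $\mathcal P$ consist of the vertex sets of these paths and all single vertices. There are at most $m^2$ distinct networks, so $|\mathcal P|\le n+m^3$.

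For the rest of this section, fix a tight cut $\delta(R)$ and put $B=V\setminus R$. Let $\mu(p,q)$ be the weight of the edges of $\delta(R)$ with levels in $(p,q]$.

**Lemma 5.** For $0\le p<q<\tau$, at least one of the following holds.

(a) Some $P\in\mathcal P$ with $P\subseteq R$ meets all of $Z_p,\dots,Z_q$.

(b) Some $L$ satisfies $R\cap\mathrm{Lo}_p\subseteq L\subseteq R\setminus\mathrm{Hi}_q$ and $c(L,R\setminus L)\le\mu(p,q)$.

*Proof.* Suppose (a) fails. By (F), $R$ contains no vertex of $\mathrm{Lo}_p\cap\mathrm{Hi}_q$, and no path of the chosen flow in $N_{pq}$ lies entirely in $R$.

Let $\varphi$, $\varphi_R$, $\varphi_B$ be the maximum flow values in $N_{pq}$ and in its subnetworks induced by $R$ and $B$. Every chosen flow path lies in $B$ or uses an edge of $\delta(R)$. Therefore
$$\varphi_R+\varphi_B\le\varphi\le\varphi_B+\mu(p,q),$$
and so $\varphi_R\le\mu(p,q)$.

Let $L$ be the source side of a minimum cut in the subnetwork on $R$. An edge of $G[R]$ outside this subnetwork has both ends in $\mathrm{Lo}_p$ or both in $\mathrm{Hi}_q$, so it does not leave $L$. Hence $c(L,R\setminus L)=\varphi_R$. ∎

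Call $\theta$ *good* if $R\cap Z_\theta\in\mathcal A_\theta$. This notion is symmetric in $R$ and $B$.

**Lemma 6.** Let $I\subseteq\{0,\dots,\tau-1\}$ be an interval containing no good value. Then there are at most $8\Lambda+1$ members of $\mathcal P$, all contained in $R$, whose union meets $Z_\theta$ for every $\theta\in I$. The same holds for $B$.

*Proof.* Assume $I\neq\emptyset$ and put $p_0=\min I$. Given $p_{i-1}$, let $p_i$ be the least $q\in I$ with $q>p_{i-1}$ for which Lemma 5(a) fails for $(p_{i-1},q)$. Suppose the process ends with $p_r$.

Each interval $[p_{i-1},p_i-1]$, and also $[p_r,\max I]$, is covered by one member of $\mathcal P$ inside $R$. For a one-point interval we use a single vertex, since $R$ meets every frontier. So $r+1$ members suffice. We assume $r\ge8\Lambda+1$ and find a good value in $I$.

*Step 1: choose a window with light ends.* For $1\le i\le r$, let $L_i$ be given by Lemma 5(b) for $(p_{i-1},p_i)$. Put
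$$\mu_i=\mu(p_{i-1},p_i),\qquad w_i=\mu_i+p_i-p_{i-1}.$$
Then $w_i\ge1$ and $\sum_i w_i\le2\tau<(5/4)^{4\Lambda}$.

Start with the single index $4\Lambda+1$, and extend the range by one index on each side, $4\Lambda$ times. The sum of the $w_i$ over the range cannot grow by a factor above $5/4$ every time. So there are indices $i,j$ with $j\ge i+2$ and
$$\eta:=w_i+w_j\le\tfrac14\sum_{i<h<j}w_h=\tfrac14(\ell+\mu^*),\tag{3}$$
where $\ell=p_{j-1}-p_i\ge1$ and $\mu^*=\mu(p_i,p_{j-1})$.

*Step 2: cut the window out of $R$.* We have
$$L_i\subseteq R\setminus\mathrm{Hi}_{p_i}\subseteq R\cap\mathrm{Lo}_{p_{j-1}}\subseteq L_j .$$
Put $X=L_j\setminus L_i$ and $b=c(X,B)$. Then $c(X,R\setminus X)\le\mu_i+\mu_j$.

The set $X$ contains $R\cap\mathrm{Hi}_{p_i}\cap\mathrm{Lo}_{p_{j-1}}$. In particular, it contains the end in $R$ of every edge counted by $\mu^*$, so $b\ge\mu^*$. For the same reason,
$$X\cap Z_\theta=R\cap Z_\theta\qquad\text{for }p_i\le\theta<p_{j-1}.\tag{4}$$

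*Step 3: show that $X$ is cheap.* If $\theta\le p_{i-1}$, then $R\cap Z_\theta\subseteq L_i$. If $\theta\ge p_j$, then $Z_\theta\cap L_j=\emptyset$. In both cases $X$ misses $Z_\theta$. So $\delta(R\setminus X)$ still splits at least $\tau-(p_j-p_{i-1})$ frontiers. By Lemma 3(a),
$$\tau-(p_j-p_{i-1})\le d(R\setminus X)\le\tau-b+\mu_i+\mu_j .$$
This rearranges to $b\le\ell+\eta$. Combining it with $\mu^*\le b$ and (3) gives $4\eta\le2\ell+\eta$, so $\eta\le2\ell/3$. Therefore
$$d(X)\le b+\eta\le\ell+2\eta\le7\ell/3 .$$

By (1), one of the $\ell$ values of $\theta$ in (4) has $\omega_\theta(\delta(X))\le28\Lambda/3<10\Lambda$. By (4), this value is good. It lies in $I$, a contradiction. ∎

## 5. Proof of Theorem 1

Fix an edge $g=xy$ of level $\tau$. By Lemma 4, it suffices to find a tight cut containing $g$ whenever one exists. We reduce this to a shortest-path problem in an acyclic digraph.

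**Nodes.** The nodes are the pairs $(\theta,A)$ with $0\le\theta<\tau$, $A\in\mathcal A_\theta$ and $\emptyset\ne A\ne Z_\theta$. We add a source $(-1,\emptyset)$ and a sink $(\tau,\emptyset)$. Note that $Z_{-1}=Z_\tau=\emptyset$.

**Arcs.** Let $(p,A)$ and $(q,A')$ be nodes with $p<q$. Call $Y\subseteq V$ *admissible* for this pair if:

1. $Y\cap Z_p=A$ and $Y\cap Z_q=A'$;
2. each of $Y$ and $V\setminus Y$ contains a union of at most $8\Lambda+1$ members of $\mathcal P$ that meets every $Z_\theta$ with $p<\theta<q$;
3. if $q=\tau$, then $x\in Y$ and $y\notin Y$.

There is an arc if an admissible set exists. Its length is the minimum, over admissible $Y$, of the weight of the edges of $\delta(Y)$ with levels in $(p,q]$.

To compute the length, try all choices of the two unions in condition 2. For each choice, the conditions only prescribe the sides of certain vertices. One minimum-cut computation then finds the best $Y$.

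**A tight cut gives a short path.** Let $\delta(R)$ be tight, with $x\in R$ and $y\notin R$. Visit the nodes $(\theta,R\cap Z_\theta)$ for all good $\theta$, in order. By Lemma 6, $R$ is admissible for each consecutive pair, including the pairs with the source and the sink. So this source–sink path has length at most $d(R)=\tau$.

**A short path gives a tight cut.** Take a source–sink path of length at most $\tau$, with indices $-1=p_0<\dots<p_r=\tau$. Let $Y_i$ attain the length of its $i$th arc. Call the edges with levels in $(p_{i-1},p_i]$ *band $i$*. The bands partition $E$.

Suppose a vertex $v$ has edges in bands $i$ and $j$, with $i<j$. Then $v\in Z_{p_h}$ for $i\le h<j$. By condition 1, the sets $Y_i,\dots,Y_j$ all agree on $v$. We can therefore define one set $Y$ that agrees with each $Y_i$ on the ends of the edges in band $i$. Then $d(Y)$ equals the length of the path, and $g\in\delta(Y)$ by condition 3.

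If $p_{i-1}\le\theta\le p_i$, each vertex of $Z_\theta$ has an edge in a band numbered at most $i$ and an edge in a band numbered at least $i$. So $Y$ agrees with $Y_i$ on $Z_\theta$. Condition 2 and the requirement $\emptyset\ne A\ne Z_\theta$ now show that $\delta(Y)$ splits every frontier. Hence it is tight.

**Running time.** There are at most $\tau(n+1)^{40\Lambda}+2$ nodes. Each arc needs at most $(|\mathcal P|+1)^{16\Lambda+2}$ minimum-cut computations. We repeat this for at most $m$ edges in each of $\mathrm{OPT}$ rounds. Since $n\le m+1$ and $\Lambda=O(\log\mathrm{OPT})$, the total is $m^{O(\log\mathrm{OPT})}$. ∎

**Arbitrary weights.** Let the weights be nonnegative rationals and let $0<\varepsilon\le1$. Guess the largest weight $w$ in an optimal bond, ignoring $e$ and $f$. Contract all heavier edges other than $e,f$. Discard the guess if $e$ or $f$ becomes a loop, and delete all other loops.

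Give $e$ and $f$ weight 1. Give every other edge $g$ weight $\lfloor mc(g)/(\varepsilon w)\rfloor+1$, or weight 1 if $w=0$. The new optimum is $O(m^2/\varepsilon)$, and rounding loses at most $\varepsilon w$ in the original weights. This gives a $(1+\varepsilon)$-approximation in time $m^{O(\log(m/\varepsilon))}$, whether or not the objective counts $e$ and $f$.

## 6. Proof of Theorem 3

Let $T=\{t\}$. Merge parallel edges. The instance is feasible exactly when $S$ lies in one component of $G-t$. Discard the other components, so that $G-t$ is connected.

For nonempty $S'\subseteq V-t$, let $\operatorname{opt}(S')$ be the minimum of $d(Y)$ over connected sets $Y$ with $S'\subseteq Y\subseteq V-t$. We need a set attaining $\operatorname{opt}(S)$.

We solve the problem for all terminal sets of size at most $k$, in order of size. This costs a factor $n^{O(k)}$. Size 1 is a minimum cut, and size 2 follows from Theorem 1. So assume $k\ge3$ and that all values for smaller sets are known.

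For the analysis, fix an optimal set $R$ for $S$. Colour $R$ red and its complement blue. In this section $\tau=W$ and $\Lambda=\lceil\log_2 2W\rceil$.

### 6.1 Dividers

Let $\emptyset\ne S'\subset S$ with $|S'|\le k/2$. Put $u(v)=\operatorname{opt}(S'\cup\{v\})$ for $v\ne t$, and $u(t)=\infty$. These values are known, because $\lfloor k/2\rfloor+1<k$. Define levels by $\lambda(xy)=\min\{u(x),u(y)\}$, and put $Z_\theta^+=Z_\theta\cup\{t\}$.

We claim that every bond $\delta(Y)$ splitting $Z_\theta^+$ has $\omega_\theta$-weight at least 1. Take $Y$ to be the side avoiding $t$. If $v\ne t$ lies in $Y$ or is adjacent to it, then adding $Y$ to an optimal set for $S'\cup\{v\}$ shows that
$$u(y)\le u(v)+d(Y)\quad\text{for all }y\in Y.$$
The set $Y$ contains some $z\in Z_\theta$. This vertex has $u(z)\ge\theta+1$, and it has a neighbour $z'$ with $u(z')\le\theta$. Apply the inequality once with $v=z'$ and once with $y=z$. Every edge of $\delta(Y)$ then has level between $\theta+1-d(Y)$ and $\theta+d(Y)$. This proves the claim.

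A *divider* is a triple $(E_1,E_2,\chi)$ obtained from some such $S'$ and some $0\le\theta<W$ as follows.

- $E_1,E_2$ are the sets of edges of level at most $\theta$ and of level greater than $\theta$, in either order.
- $\chi$ is a red/blue colouring of $Z_\theta^+$ whose red set is $X\cap Z_\theta^+$ for some $X$ with $\omega_\theta(\delta(X))\le12\Lambda$.

By Lemma 1, all dividers can be listed in time $2^kn^{O(\Lambda)}$. The colouring $\chi$ covers every vertex incident with both $E_1$ and $E_2$.

A divider is *correct* if $\chi$ agrees with the colouring given by $R$. It *divides* $U_1$ from $U_2$ if all edges incident with $U_i$ lie in $E_i$, for $i=1,2$.

**Lemma 7.** Let $R_1,R_2\subseteq R$ be disjoint connected sets that both meet $S$ and together contain $S$. Put
$$X=R\setminus(R_1\cup R_2),\qquad b=c(X,V\setminus R),\qquad \kappa=\sum_{i=1,2}c(R_i,R\setminus R_i).$$
If $b\ge2\kappa$, some correct divider divides $R_1$ from $R_2$.

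*Proof.* By symmetry, assume $S'=S\cap R_1$ has size at most $k/2$, and use its levels. Since $R$ is connected, $\kappa>0$. We have $d(R_1)+d(R_2)=d(R)-b+\kappa$. So exactly $b-\kappa>0$ integers $\theta$ satisfy
$$d(R_1)\le\theta<d(R)-d(R_2).$$

Fix such a $\theta$. Every $v\in R_1$ has $u(v)\le d(R_1)$, so all edges at $R_1$ have level at most $\theta$. Every $v\ne t$ in or adjacent to $R_2$ satisfies $d(R)\le u(v)+d(R_2)$, by optimality of $R$. So all edges at $R_2$ have level greater than $\theta$. In particular, $R\cap Z_\theta^+=X\cap Z_\theta^+$.

Finally, $d(X)\le b+\kappa\le3(b-\kappa)$. By (1), one of these values of $\theta$ has $\omega_\theta(\delta(X))\le12\Lambda$. ∎

### 6.2 Long stretches of the solution contain dividers

For an edge $g$ of a spanning tree $J$, let $\operatorname{load}_J(g)$ be the total weight of the edges of $G$ whose path in $J$ uses $g$. Edges outside $J$ have load 0. We use Räcke's theorem [13] in the spanning-tree form given by Andersen and Feige [1, Sections 4.5 and 5]. Duan [7] used related trees for approximation.

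> In polynomial time one can find a distribution on polynomially many spanning trees $J$ such that $\mathbb E[\operatorname{load}_J(g)]\le\alpha\,c(g)$ for every edge $g$, where $\alpha=O(\log^2n)$.

Take $\alpha$ to be a positive integer, and put $D=40\alpha+1$ and $H=(2\Lambda+1)D+2$.

A *hop* is a single edge of $G$, or a possibly trivial path in one of these trees. There are polynomially many hops, and subpaths of hops are hops. Let $\Gamma$ be the graph on $R$ in which two vertices are adjacent if a hop inside $R$ joins them.

Let $\mathcal S$ be a tree in $\Gamma$ that contains $S$ and has the fewest edges. Represent each of its edges by a hop inside $R$. For a subtree $\mathcal S'$, let $U(\mathcal S')$ consist of its nodes and all vertices of its hops.

A *segment* is a maximal path of $\mathcal S$ whose inner nodes have degree two and are not in $S$. All leaves lie in $S$, so there are fewer than $2k$ segments.

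**Lemma 8.** Delete $H$ consecutive edges of a segment, together with the nodes between them. Let $\mathcal S_1,\mathcal S_2$ be the remaining subtrees. Then some correct divider divides $U_1=U(\mathcal S_1)$ from $U_2=U(\mathcal S_2)$.

*Proof.* Both subtrees meet $S$, and together they contain it. By minimality of $\mathcal S$, their distance in $\Gamma$ is at least $H$. So $U_1$ and $U_2$ have distance at least $H-2=(2\Lambda+1)D$.

For $v\in R$, let $\rho(v)$ be its distance from $U_1$ in $\Gamma$. For $1\le j\le2\Lambda+1$, choose $L_j$ to minimise $\kappa_j=c(L_j,R\setminus L_j)$ subject to
$$\{\rho\le(j-1)D\}\subseteq L_j\subseteq\{\rho<jD\}.$$
These sets are nested, contain $U_1$ and avoid $U_2$. Also $1\le\kappa_j\le W$. For $j\le2\Lambda$, put $b_j=c(L_{j+1}\setminus L_j,V\setminus R)$.

Fix $j$ with $1<j<2\Lambda+1$, and let $Y=L_{j+1}\setminus L_{j-1}$. This set contains all vertices with $(j-1)D\le\rho\le jD$, and $\rho$ changes by at most 1 along each edge of $G[R]$. By max-flow min-cut, $G[Y]$ therefore carries a flow of value $\kappa_j$ on paths from $\{\rho=(j-1)D\}$ to $\{\rho=jD\}$.

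Choose one of the trees $J$ with $\sum_{g\in\delta(Y)}\operatorname{load}_J(g)\le\alpha\,d(Y)$. Call an edge of $G[Y]$ *bad* if its path in $J$ leaves $Y$. The bad edges have total weight at most $\alpha\,d(Y)$.

If a path in $G[Y]$ has no bad edge, the path in $J$ between its ends stays in $Y$. So a path with $r$ bad edges has ends at distance at most $2r+1$ in $\Gamma$. Every flow path therefore has at least $(D-1)/2=20\alpha$ bad edges. Summing over the flow gives
$$20\kappa_j\le d(Y)\le\kappa_{j-1}+\kappa_{j+1}+b_{j-1}+b_j.\tag{5}$$

Suppose $b_j<2(\kappa_j+\kappa_{j+1})$ for all $j$. Then (5) gives $16\kappa_j<3(\kappa_{j-1}+\kappa_{j+1})$. So every interior term of the sequence $(\kappa_j)$ has a neighbour more than twice as large. Starting at $j=\Lambda+1$ and moving to such a neighbour $\Lambda$ times, we reach a value above $2^\Lambda>W$. This is impossible.

Hence some $j$ has $b_j\ge2(\kappa_j+\kappa_{j+1})$. Let $R_1$ be the component of $G[L_j]$ containing $U_1$. Let $R_2$ be the component of $G[R\setminus L_{j+1}]$ containing $U_2$. Lemma 7 applies, since $b\ge b_j$ and $\kappa\le\kappa_j+\kappa_{j+1}$. ∎

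### 6.3 The recursion

The procedure $\mathrm{Solve}(F,\chi,Q,r)$ takes an edge set $F$, a partial colouring $\chi$, a nonempty set $Q$ of vertices that $\chi$ colours red, and a depth bound $r$. It looks for a colouring of $V$ that extends $\chi$ and in which $Q$ is connected by red paths using edges of $F$. The *cost* of a colouring is the weight of the bichromatic edges of $F$.

The procedure returns the cheapest of the following candidates, or fails if there is none. Choices that give a vertex both colours are skipped.

1. Choose a connected union of at most $2kH$ hops that contains $Q$ and uses only edges of $F$. Colour it red. Complete the colouring by a minimum cut in $(V,F)$.
2. If $r>0$, choose a divider $(E_1,E_2,\chi')$ and a walk $P$ in $F$ made of $H$ hops, with ends $x_1,x_2$. Partition $Q\setminus V(P)$ into possibly empty sets $Q_1,Q_2$. Let $\psi$ combine $\chi$ and $\chi'$ and colour $P$ red. For $i=1,2$, call $\mathrm{Solve}(F\cap E_i,\psi,Q_i\cup\{x_i\},r-1)$. If both calls succeed, use the $i$th result on the ends of the edges in $E_i$.

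In case 2, the two results agree on all vertices incident with both $E_1$ and $E_2$. So their costs add, and $P$ joins their red connections. Every candidate is therefore valid.

For a subtree $\mathcal S'$ of $\mathcal S$, let
$$\Phi(\mathcal S')=\sum_\sigma\lceil\log_2(1+a_\sigma)\rceil,$$
where $a_\sigma$ is the number of edges of segment $\sigma$ in $\mathcal S'$.

**Claim.** Suppose $\chi$ agrees with $R$, the nodes of $\mathcal S'$ include $Q$, the hops of $\mathcal S'$ use only edges of $F$, and $r\ge\Phi(\mathcal S')$. Then Solve returns a colouring of cost at most $c(\delta(R)\cap F)$.

*Proof.* We use induction on $r$. If all $a_\sigma<H$, apply case 1 to the hops of $\mathcal S'$, or to a trivial hop if $\mathcal S'$ is a single node. The colouring given by $R$ is one possible completion, so the bound holds.

Otherwise, some segment meets $\mathcal S'$ in a path with at least $H$ edges. Let $P$ consist of the hops of its middle $H$ edges, and take the correct divider from Lemma 8.

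Removing these edges and the nodes between them leaves two subtrees of $\mathcal S'$. They partition $Q\setminus V(P)$, and their hops lie in $F\cap E_1$ and $F\cap E_2$ respectively. In each subtree, $a_\sigma$ is at least halved for this segment, so $\Phi$ drops by at least 1. Apply the induction hypothesis to both subtrees and add the costs. ∎

Call Solve with $F=E$, $Q=S$ and $r=2k\lceil\log_2n\rceil$, colouring $S$ red and $t$ blue. By the claim, the result costs at most $d(R)$. Its red component containing $S$ is therefore optimal.

Throughout the recursion, $|Q|=O(k\log n)$. So each call tries $n^{O(k+H)}$ choices, and the depth is $O(k\log n)$. Since $H=O(\log^2n\log W)$, the total time is $n^{O(k^2\log^3n\log W)}$. This proves Theorem 3. ∎
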